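\documentclass{amsart}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\bA}{\mathbf A}
\newcommand{\bO}{\mathbf O}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
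\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary*}{Corollary}

\begin{document}

\title[Curves on wonderful compactifications]{Proof of the motivic Batyrev--Manin--Peyre principle for curves of any genus on wonderful compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Grothendieck ring of varieties; Wonderful compactifications; Principal bundles; Hecke modifications}

\begin{abstract}
Let $X$ be the wonderful compactification of a split adjoint semisimple group $G$ over a perfect field. Let $C$ be a smooth projective curve of any genus with a rational point. We consider the space of morphisms $C\to X$ that meet $G$ and have a given multidegree. We prove that its normalized class in the Grothendieck ring of varieties converges to the motivic Tamagawa number of $X$ as the multidegree moves away from the boundary of the movable cone. The convergence holds for the dimensional filtration, as in Peyre's question.

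The main step is a motivic mixing theorem: up to terms of large codimension, the class of the variety of Hecke modifications between two $G$-bundles on $C$ does not change when one of the bundles is altered by an element of a root subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a perfect field. We denote by $\cM$ the Grothendieck ring of $k$-varieties with $\LL=[\A^1]$ inverted. In positive characteristic we identify, as usual, the classes of varieties related by a radicial surjective morphism. For a real number $m$, let $F_m\subset\cM$ be spanned by the elements $[Y]\LL^{-j}$ with $\dim Y-j\le m$. This is the \emph{dimensional filtration}, and $\hM$ denotes the corresponding completion.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ with a point $x_0\in C(k)$. Given a smooth projective variety $X$, a dense open subset $X'$ and $\delta\in\Pic(X)^\vee$, let $\Hom^\delta(C,X)_{X'}$ be the scheme of morphisms $C\to X$ of multidegree $\delta$ whose image meets $X'$. The following motivic analogue of Manin's conjecture goes back to Peyre \cite[Question~5.4]{Pe}. We refer to \cite[Question~1]{Fa2} for this formulation and for the definition of Fano-like varieties.

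\begin{question}
Suppose that $X$ is Fano-like. Is there an open subset $X'$ such that
\[
[\Hom^\delta(C,X)_{X'}]\,\LL^{\delta\cdot K_X}
\]
converges in $\hM$, as $\delta$ moves inside the dual of the effective cone arbitrarily far from its boundary?
\end{question}

The expected limit is a motivic version of Peyre's constant, and a positive answer is known as the \emph{motivic Batyrev--Manin--Peyre principle}. In this paper we prove it, with the expected limit, for the wonderful compactification of every split adjoint semisimple group. There is no restriction on the type of the group, on the genus, or on the characteristic.

Several known cases of the principle are proved only for the filtration by Hodge weights, where it is enough to exhibit cancellation in cohomology. For the dimensional filtration one has to cut the moduli spaces into pieces and compare the pieces. We do this by viewing a curve on the wonderful compactification as a Hecke modification between two trivial $G$-bundles. We show that the two bundles may be replaced by very unstable ones, for which the class can be computed.

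\subsection{History of the topic}
The closest earlier results known to us are the following.

\smallskip $\bullet$ Over number fields, Manin's conjecture for wonderful compactifications is a theorem of Shalika, Takloo-Bighash and Tschinkel \cite{STT}. Gorodnik, Maucourant and Oh \cite{GMO} derived it from adelic mixing. See \cite{TTT} for recent extensions. These proofs are analytic and give no information on classes in $\hM$.

\smallskip $\bullet$ For split toric varieties the principle holds for the dimensional filtration, by work of Bourqui \cite{Bo}, Bilu, Das and Howe \cite{BDH}, and Faisant \cite{Fa2,Fa3}. Weighted projective stacks in any genus are treated by Aytekin \cite{Ay}.

\smallskip $\bullet$ For equivariant compactifications of vector groups it holds for the weight filtration. This is due to Faisant \cite{Fa1}, building on Chambert-Loir and Loeser \cite{CL} and Bilu \cite{Bi}.

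\smallskip $\bullet$ Rational curves on hypersurfaces of low degree are treated, for the weight filtration, by Bilu and Browning \cite{BB}. Burel \cite{Bu} studies curves of higher genus on such hypersurfaces.

\smallskip
Some of our tools are borrowed. The plan of deducing the count from mixing is that of \cite{GMO}. Section~\ref{sect:red1} uses the description of maps by poles and principal parts \cite{Gr,BHMM}, together with power structures and motivic Euler products \cite{GLM,Bi}. When $g=0$ that computation alone proves Theorem~\ref{th:main}. In Section~\ref{sect:red2} we use the action of $\mathrm{SL}_2$ on a plane of root subgroups, which is familiar from Kazhdan's proof of property~(T) and from Fourier expansions of automorphic forms. The new ingredients are Theorems~\ref{th:mix} and~\ref{th:lin}, which handle positive genus.

\section{Main results}\label{sect:main}

Let $G$ be a split adjoint semisimple $k$-group of rank $r$, with opposite Borel subgroups $B=TN$ and $B^-=TN^-$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $2\rho$ the sum of the positive roots, and $U_\alpha$ the root subgroups. The fundamental coweights $\omega_1,\dots,\omega_r$ form a basis of the cocharacter lattice $\Lambda$ of $T$. Let $Q^\vee\subset\Lambda$ be the coroot lattice. For a dominant coweight $\delta=\sum d_i\omega_i$ put
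\[
|\delta|=\sum d_i,\qquad d_{\min}=\min_i d_i,\qquad e(\delta)=\la2\rho,\delta\ra+|\delta|.
\]
For two families of elements of $\hM$ indexed by dominant coweights, we write $x_\delta\approx x'_\delta$ if there are constants $c$ and $\epsilon>0$ such that
\[
x_\delta-x'_\delta\in F_{e(\delta)-\epsilon d_{\min}+c}\qquad\text{for all }\delta.
\]
This relation is preserved under multiplication by a fixed element of $\hM$.

Let $X$ be the wonderful compactification of $G$; see \cite{DP,DS} and \cite[Section~6.1]{BK}. Its Picard group is the weight lattice. The components $X_1,\dots,X_r$ of $X-G$ have classes $\alpha_1,\dots,\alpha_r$ and span the effective cone, and $-K_X=2\rho+\sum\alpha_i$. So the multidegrees in the Question are the dominant $\delta\in Q^\vee$, the anticanonical degree is $e(\delta)$, and the limit is taken as $d_{\min}\to\infty$.

The variety $X$ is cellular of Picard rank $r$. Hence there are unique integers $l_j$ with
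\begin{equation}\label{eq:lj}
(1-\LL^{-1})^r\,[X]\,\LL^{-\dim X}=\prod_{j\ge2}(1-\LL^{-j})^{-l_j}.
\end{equation}
Let $J$ be the Jacobian of $C$ and $\zeta_C(s)=\sum_n[\Sym^nC]s^n$. The \emph{motivic Tamagawa number} is
\[
\tau=\LL^{(1-g)\dim X}\left(\frac{[J]\,\LL^{-g}}{1-\LL^{-1}}\right)^{r}\ \prod_{j\ge2}\zeta_C(\LL^{-j})^{l_j}\in\hM .
\]
The last factor is the motivic Euler product of \eqref{eq:lj} over $C$. The expression in brackets is the value of $(1-\LL s)\zeta_C(s)$ at $s=\LL^{-1}$.

\begin{theorem}\label{th:main}
For dominant $\delta\in Q^\vee$ one has
\[
[\Hom^\delta(C,X)_G]\approx\tau\,\LL^{e(\delta)}.
\]
In particular, $[\Hom^\delta(C,X)_G]\,\LL^{-e(\delta)}$ converges to $\tau$ in $\hM$ as $d_{\min}\to\infty$.
\end{theorem}

\begin{corollary*}
If $d_{\min}$ is large, then $\Hom^\delta(C,X)_G$ is geometrically irreducible of dimension $e(\delta)+(1-g)\dim X$.
\end{corollary*}
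\begin{proof}
Apply the virtual Poincar\'e polynomial to Theorem~\ref{th:main}. Its leading term shows that the dimension is as stated, and that exactly one geometric component has this dimension. By deformation theory no component is smaller.
\end{proof}

Both sides of Theorem~\ref{th:main} are multiplicative in $G$. \emph{From now on $G$ is simple.}

We identify a constructible set over $k$ with its set of $\bar k$-points; our conventions are collected in the Appendix. Put $K=\bar k(C)$. For $y\in C(\bar k)$ let $\cO_y\subset K_y$ be the completed local ring and its fraction field. Let $\bA$ be the ring of adeles of $K$ and $\bO=\prod\cO_y$. Let $\bA_k\subset\bA$ be the ring of adeles of $k(C)$. We choose uniformizers $t_y$ depending constructibly on $y$, by taking $t_y=z-z(y)$ wherever a fixed function $z\in k(C)$ is \'etale. We write $t^\lambda$ for $\lambda(t_y)$.

An element of $G(\cO_y)t^\lambda G(\cO_y)$, with $\lambda$ dominant, is said to have \emph{type} $\lambda$. The type of $h\in G(\bA)$ is the sum of the types $\lambda_y$ of its components. Put $\Gr=G(\bA)/G(\bO)$, and let $\Gr_\delta\subset\Gr$ be the set of points of type $\delta$. For $a,b\in G(\bA)$ put
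\[
\Mod_\delta(a,b)=\{\gamma\in G(K):\ a^{-1}\gamma b\text{ has type }\delta\}.
\]
This is the set of Hecke modifications of type $\delta$ between the $G$-bundles defined by $a$ and $b$. It depends on $a$ only through $p=aG(\bO)\in\Gr$, and we also denote it by $\Mod_\delta(p,b)$. An arc of type $\lambda$ has order $\la\alpha_i,\lambda\ra$ along $X_i$. Therefore
\begin{equation}\label{eq:hom}
\Hom^\delta(C,X)_G=\Mod_\delta(1,1).
\end{equation}

We deduce Theorem~\ref{th:main} from the following mixing property.

\begin{theorem}\label{th:mix}
Let $\bE\subset G(\bA_k)$ be the subgroup generated by $G(k(C))$ and the groups $U_\alpha(\bA_k)$, where $\alpha$ runs over the long roots. Then for $a,b\in G(\bA_k)$ and $x,x'\in\bE$ one has
\[
[\Mod_\delta(xa,x'b)]\approx[\Mod_\delta(a,b)].
\]
\end{theorem}

Theorem~\ref{th:mix} in turn follows from a statement about averages over unipotent subgroups. Call a subgroup of $N$ \emph{standard} if it is generated by the $U_\alpha$ with $\alpha$ in an upper ideal of the poset of positive roots. Fix $b\in G(\bA_k)$. For $p\in\Gr$ and a $G(K)$-conjugate $V$ of a standard subgroup, put
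\[
Y_\delta(V,p)=V(K)\backslash\{(p',\gamma):\ p'\in V(\bA)p,\ \gamma\in\Mod_\delta(p',b)\},
\]
where $V(K)$ acts by left multiplication on both entries. This is a constructible set by Lemma~\ref{lm:slice}. Note that $Y_\delta(1,p)=\Mod_\delta(p,b)$.

\begin{theorem}\label{th:lin}
Fix $i\in\{1,\dots,r\}$. Let $U$, respectively $U_2$, be generated by the $U_\alpha$ with $\la\alpha,\omega_i\ra\ge1$, respectively $\la\alpha,\omega_i\ra\ge2$. Let $S$ be a constructible set. Let $p_1,p_2:S\to\Gr$ be constructible maps such that $p_2(s)\in U(\bA)p_1(s)$ for all $s$. Then
\[
\Bigl[\,\coprod_{s\in S}Y_\delta(U_2,p_1(s))\Bigr]\approx\Bigl[\,\coprod_{s\in S}Y_\delta(U_2,p_2(s))\Bigr].
\]
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sect:red1} derives Theorem~\ref{th:main} from Theorem~\ref{th:mix}, and Section~\ref{sect:red2} derives Theorem~\ref{th:mix} from Theorem~\ref{th:lin}. Theorem~\ref{th:lin} is proved in Section~\ref{sect:proof}, which begins with an outline. In Section~\ref{sect:app} we extend Theorem~\ref{th:main} to arbitrary pairs of $G$-bundles. The Appendix contains the facts we need on constructible sets and Euler products.

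\section{Reducing Theorem~\ref{th:main} to Theorem~\ref{th:mix}}\label{sect:red1}

Most of this section is devoted to the following computation, which does not use Theorem~\ref{th:mix}.

\begin{proposition}\label{pr:unstable}
Let $\mu_1,\mu_2\in\Lambda$ satisfy $\la\alpha_i,\mu_1\ra\le-2g$ and $\la\alpha_i,\mu_2\ra\ge2g$ for all $i$. Let $a=t^{\mu_1}$ and $b=t^{\mu_2}$, regarded as adeles concentrated at $x_0$. Then for dominant $\delta\in\mu_2-\mu_1+Q^\vee$ one has $[\Mod_\delta(a,b)]\approx\tau\,\LL^{e(\delta)}$.
\end{proposition}

\subsection{A dimension count}\label{sect:count}
Fix $i$. Let $P=MU\supset B$ be the parabolic subgroup defined by $\omega_i$, where $M$ is the centralizer of $\omega_i$. Let $h\in G(\bA)$ have type $\delta$. We call a point $y$ \emph{good} for $h$ if
\[
y\ne x_0\quad\text{and}\quad h_y\in P(\cO_y)\,t^{\lambda_y}G(\cO_y),
\]
and \emph{bad} otherwise. A point $y\ne x_0$ with $\lambda_y=0$ is good.

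We divide $\Gr_\delta$ into finitely many \emph{strata}. A stratum is obtained by fixing $\lambda_{x_0}$ and, for each $\lambda\ne0$, the numbers of good and of bad points $y\ne x_0$ of type $\lambda$. On a given stratum, let $\sigma$ be the number of good points of type $\omega_i$, and let $z$ be the number of bad points other than $x_0$. Put
\[
\kappa=z+|\lambda_{x_0}|+\sum_{y\ne x_0,\ \lambda_y\ne0}(|\lambda_y|-1).
\]

\begin{lemma}\label{lm:count}
The stratum has dimension at most $e(\delta)-\kappa$. Moreover $\kappa\ge z$ and $\max(\sigma,\kappa)\ge d_i/3$.
\end{lemma}
\begin{proof}
The $G(\cO_y)$-orbit of $t^\lambda$ in the affine Grassmannian is irreducible of dimension $\la2\rho,\lambda\ra$. The $N(\cO_y)$-orbit has the same dimension, so the $P(\cO_y)$-orbit is open and dense in it. Thus a point $y\ne x_0$ of type $\lambda\ne0$, together with its position on $C$, contributes $\la2\rho,\lambda\ra+1$ parameters if it is good, and fewer if it is bad. The point $x_0$ contributes $\la2\rho,\lambda_{x_0}\ra$. This proves the first assertion, and $\kappa\ge z$ is clear.

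We have $d_i=\sum_y\la\alpha_i,\lambda_y\ra$. The points $y\ne x_0$ with $|\lambda_y|=1$ contribute at most $\sigma+z$ to this sum. If $|\lambda_y|\ge2$, then $\la\alpha_i,\lambda_y\ra\le2(|\lambda_y|-1)$. Hence $d_i\le\sigma+2\kappa$.
\end{proof}

We shall apply the lemma through the map
\begin{equation}\label{eq:toGr}
\Mod_\delta(a,b)\to\Gr_\delta,\qquad\gamma\mapsto a^{-1}\gamma b\,G(\bO).
\end{equation}
Its non-empty fibres are cosets of $G(K)\cap bG(\bO)b^{-1}$, the automorphism group of the bundle defined by $b$. Their dimension depends only on $b$.

Let $\iota$ be the Chevalley anti-involution of $G$, which fixes $T$ pointwise and exchanges $N$ and $N^-$. It preserves types, so it gives a bijection
\begin{equation}\label{eq:iota}
\Mod_\delta(a,b)\cong\Mod_\delta(\iota(b)^{-1},\iota(a)^{-1}).
\end{equation}

\subsection{The big cell}
Let $G^\circ=NTN^-$. For $a,b$ as in Proposition~\ref{pr:unstable}, put $\Mod^\circ_\delta=\Mod_\delta(a,b)\cap G^\circ(K)$.

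\begin{lemma}\label{lm:bigcell}
$[\Mod_\delta(a,b)]\approx[\Mod^\circ_\delta]$.
\end{lemma}
\begin{proof}
Consider the irreducible projective representation of $G$ whose lowest weight is minus the $i$-th fundamental weight. Let $v$ be a lowest weight vector and $v^*$ the corresponding coordinate. The complement of $G^\circ$ is the union over $i$ of the divisors $v^*(\gamma v)=0$. Fix $i$ and let $\gamma\in\Mod_\delta(a,b)$ lie on the $i$-th divisor. Put $h=a^{-1}\gamma b$. Since $a,b\in T(\bA)$, we have $v^*(h_yv)=0$ for all $y$.

We claim that a point $y$ of type $\omega_i$ cannot be good for both $h$ and $\iota(h)$. Represent elements of $G(K_y)$ by integral matrices with non-zero reduction. Every weight other than the lowest one exceeds it by a sum of simple roots involving $\alpha_i$. So the reduction of $t^{\omega_i}$ is $v\otimes v^*$, and the reduction of $h_y$ has rank one. Suppose that $y$ is good for $h$ and for $\iota(h)$. Then this reduction is proportional to $(qv)\otimes(v^*q^-)$, with $q\in P(\bar k)$ and $q^-\in\iota(P)(\bar k)$. The group $P$ preserves the line spanned by $v^*$, and $\iota(P)$ preserves the line spanned by $v$. Hence $v^*(h_yv)\ne0$, a contradiction.

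Consider the stratum containing $h$. If $\kappa\ge d_i/3$, its dimension is at most $e(\delta)-d_i/3$. Otherwise $\sigma\ge d_i/3$. Then $\iota(h)$ has at least $d_i/3$ bad points other than $x_0$, and its own stratum has dimension at most $e(\delta)-d_i/3$. We conclude by \eqref{eq:toGr} and \eqref{eq:iota}.
\end{proof}

\subsection{The local factor}
We use the following facts from \cite[Section~6.1]{BK}. The components of $X-G^\circ$ are $X_1,\dots,X_r$ and the closures $X_{r+1},\dots,X_{2r}$ of the $B\times B^-$-orbits of codimension one in $G$. The classes of the latter are the fundamental weights. The complement of their union is $N\times\A^r\times N^-$, where $T\subset\A^r$ via the simple roots. In particular, all $2r$ divisors are $k$-rational.

The group $\Gamma=N\times B^-$ acts on $X$ by left and right multiplication, simply transitively on $G^\circ$. The determinant of its infinitesimal action is a section of $-K_X$. By the facts just recalled, its divisor is $\sum_{i\le r}X_i+2\sum_{j\le r}X_{r+j}$. Likewise, the function $u\xi v\mapsto\alpha_i(\xi)$ on $G^\circ=NTN^-$ has divisor $X_i-\sum_j\la\alpha_i,\alpha_j^\vee\ra X_{r+j}$.

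Put $\cO=\bar k[[t]]$. We identify $n\in\N^{2r}$ with the pair $(\lambda,\theta)=(\sum n_i\omega_i,\sum n_{r+j}\alpha_j^\vee)$, and put
\[
|n|=\sum n_j,\qquad w(n)=|\lambda|+\la2\rho,\theta\ra.
\]
Let $S_n\subset X(\cO)$ be the set of arcs having order $n_j$ along $X_j$ for all $j$. An arc $u\xi v\in S_n$ has type $\lambda$, the valuation of $\xi$ is $\lambda-\theta$, and the determinant above has order $w(n)$ along it.

The group $\Gamma(\cO)$ acts freely on $S_n$. A set of representatives $A_n\subset S_n$ is formed by the arcs $ut^{\lambda-\theta}v$, where $u\in N(\bar k[t^{-1}])$ and $v\in N^-(\bar k[t^{-1}])$ are trivial at $t=\infty$. The coordinates of $u$ and $v$ are rational functions on $X$ that are regular on $G^\circ$. So their poles are bounded in terms of $n$, and $A_n$ is a constructible set. The set $A_0$ is a point.

\begin{lemma}\label{lm:local}
Put $a_n=[A_n]\LL^{-w(n)}$. There is $0<\epsilon\le1$ such that
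\[
a_n\in\LL^{-1}+F_{-2}\ \text{ if }|n|=1,\qquad a_n\in F_{-\max(2,\epsilon|n|)}\ \text{ if }|n|\ge2.
\]
Moreover $(1-\LL^{-1})^r\sum_na_n=[X]\,\LL^{-\dim X}$.
\end{lemma}
\begin{proof}
Let $J_m$ denote $m$-jets. For large $m$ put $\vol S_n=[J_mS_n]\LL^{-(m+1)\dim X}$. We compute this volume as in the change of variables formula of \cite{DL}.

Let $w=w(n)$, $m\ge2w$ and $x\in S_n$. The Jacobian of the orbit map $\Gamma\to X$ of $x$ has order $w$. By Hensel's lemma, every arc congruent to $x$ modulo $t^{m+1}$ is obtained from $x$ by an element of $\Gamma(\cO)$ congruent to $1$ modulo $t^{m+1-w}$. Thus the $m$-jet of $x$ determines its orbit. Since the action on arcs is free, the stabilizer of this jet in $J_m\Gamma$ is the kernel of the differential of the orbit map on
\[
t^{m+1-w}\,\mathrm{Lie}(\Gamma)_\cO/t^{m+1}\,\mathrm{Lie}(\Gamma)_\cO.
\]
This kernel is a vector space of dimension $w$. So the fibres of $J_m\Gamma\times A_n\to J_mS_n$ are affine spaces of dimension $w$, and Lemma~\ref{lm:constr} gives
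\[
\vol S_n=(1-\LL^{-1})^ra_n.
\]

Suppose $|n|=1$ and $n_j=1$. Then $S_n$ consists of the arcs transversal to $X_j$ at a smooth point of $X-G^\circ$. Since $X_j$ is rational, $\vol S_n\in\LL^{-1}+F_{-2}$. If $|n|\ge2$, an arc in $S_n$ is centred at a singular point of $X-G^\circ$ or is tangent to this divisor. Hence $\vol S_n\in F_{-2}$.

Finally, cover $X$ by finitely many \'etale charts in which $X-G^\circ$ is quasi-finite over a coordinate hyperplane, with fibres of length at most some integer $c$. Fix all coordinates of an arc but the last one. If the arc has order at least $m$ along $X-G^\circ$, Weierstrass preparation leaves finitely many possibilities for its last coordinate modulo $t^{\lceil m/c\rceil}$. So such arcs have volume in $F_{-m/c}$. This gives the remaining bound with $\epsilon=1/c$. It also shows that $\sum\vol S_n$ converges to the total volume $[X]\LL^{-\dim X}$.
\end{proof}

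\subsection{The global computation}
Let $\Conf_n$ be the set of functions $C(\bar k)\to\coprod_{n'}A_{n'}$ whose value is $A_0$ at almost all points and whose indices add up to $n$. It maps to $\cD_n=\prod_{j=1}^{2r}\Sym^{n_j}C$.

\begin{proof}[Proof of Proposition~\ref{pr:unstable}]
Put $n=(\delta,\ \delta+\mu_1-\mu_2)$. The inverse of the Cartan matrix has non-negative entries, and its diagonal entries are at least $1/2$. So $n_{\min}=\min n_j$ is at least $d_{\min}/2$ minus a constant. We may assume that $d_{\min}$ is large.

To $\gamma=u\xi v\in\Mod_\delta^\circ$ attach the $\Gamma(\cO_y)$-orbits of the components of $a^{-1}\gamma b$. This gives a point of $\Conf_n$. It lies over the subset $\cP\subset\cD_n$ of tuples $(D_1,\dots,D_{2r})$ satisfying the linear equivalences
\begin{equation}\label{eq:principal}
D_i\sim\sum_j\la\alpha_i,\alpha_j^\vee\ra D_{r+j}+\la\alpha_i,\mu_2-\mu_1\ra x_0,\qquad i=1,\dots,r.
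\end{equation}
Indeed, the difference of the two sides is the divisor of $\alpha_i(\xi)$.

Conversely, take a point of $\Conf_n$ over $\cP$. It determines $\xi$ up to $T(\bar k)$. Given $\xi$, it prescribes the class of $u$ in $aN(\bO)a^{-1}\backslash N(\bA)$ and the class of $v$ in $N^-(\bA)/bN^-(\bO)b^{-1}$. The group $aN(\bO)a^{-1}$ is filtered by the adelic lattices of the line bundles $\cO_C(-\la\alpha,\mu_1\ra x_0)$, $\alpha>0$. These have vanishing $H^1$. So a suitable $u\in N(K)$ exists, and it is unique up to the split unipotent group $N(K)\cap aN(\bO)a^{-1}$. The same holds for $v$. By Riemann--Roch the dimensions of the two unipotent groups add up to
\[
\la2\rho,\mu_2-\mu_1\ra+(1-g)(\dim G-r).
\]
Since $w(n)=e(\delta)-\la2\rho,\mu_2-\mu_1\ra$, Lemma~\ref{lm:constr} gives
\begin{equation}\label{eq:exact}
[\Mod^\circ_\delta]\,\LL^{-e(\delta)}=\LL^{(1-g)(\dim G-r)}(\LL-1)^r\,[\Conf_n|_\cP]\,\LL^{-w(n)}.
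\end{equation}

By Lemma~\ref{lm:local} and \eqref{eq:lj}, we can apply Lemma~\ref{lm:euler}. It gives an equality of classes over $\cD_n$,
\[
[\Conf_n]\,\LL^{-w(n)}=\sum_{n'+n''=n}\LL^{-|n'|}[\cD_{n'}]\cdot R_{n''},\qquad R_{n''}\in F_{-\epsilon|n''|/2}.
\]
Restrict it to $\cP$. The terms with $|n''|>n_{\min}/2$ lie in $F_{-\epsilon n_{\min}/4}$. In the other terms every $n'_j$ is at least $n_{\min}/2>2g-2$. There we may choose the last $r$ divisors of $\cD_{n'}$ freely, and \eqref{eq:principal} confines each of the first $r$ divisors to a non-special complete linear system. As $[\Sym^mC]=[J][\P^{m-g}]$ for $m>2g-2$, such a term equals
\[
\bar R_{n''}\,[J]^r\prod_{j=1}^{2r}[\P^{n'_j-g}]\LL^{-n'_j}
=\bar R_{n''}\,[J]^r\prod_{j=1}^{2r}\frac{\LL^{-g}-\LL^{-n'_j-1}}{1-\LL^{-1}},
\]
where $\bar R_{n''}$ is the image of $R_{n''}$ in $\cM$. By Lemma~\ref{lm:euler} we have $\sum\bar R_{n''}=\prod\zeta_C(\LL^{-j})^{l_j}$. So, modulo $F_{c-\epsilon n_{\min}/4}$ for a constant $c$, the right side of \eqref{eq:exact} is
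\[
\LL^{(1-g)(\dim G-r)}(\LL-1)^r\,[J]^r\,\frac{\LL^{-2gr}}{(1-\LL^{-1})^{2r}}\prod_{j\ge2}\zeta_C(\LL^{-j})^{l_j}=\tau.
\]
Lemma~\ref{lm:bigcell} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $\alpha$ is a long root and $z\in\bA_k^\times$, then $\alpha^\vee(z)$ is a product of elements of $U_{\pm\alpha}(\bA_k)$. The coroots of the long roots generate $Q^\vee$. Hence $\bE$ contains $\mu(z)$ for every $\mu\in Q^\vee$. Choose $\mu_1,\mu_2\in Q^\vee$ as in Proposition~\ref{pr:unstable}. By Theorem~\ref{th:mix} we have $[\Mod_\delta(1,1)]\approx[\Mod_\delta(t^{\mu_1},t^{\mu_2})]$. Now apply the proposition and \eqref{eq:hom}.
\end{proof}

\section{Reducing Theorem~\ref{th:mix} to Theorem~\ref{th:lin}}\label{sect:red2}

We first compare the sets $Y_\delta(V,p)$ for different $V$. Let $V'\subset V$ be conjugates of standard subgroups, with $V'$ normal in $V$ and $\bar V=V/V'$ a vector group. Let $p\in\Gr$. Suppose that the stabilizer of $p$ in $V(\bA)$ maps onto the adelic lattice $\cV(\bO)\subset\bar V(\bA)$ of a vector bundle $\cV$. Then $H^1(\cV)=\bar V(\bA)/(\bar V(K)+\cV(\bO))$, and there is a map
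\[
\pi:Y_\delta(V,p)\to H^1(\cV),\qquad(vp,\gamma)\mapsto\bar v.
\]

\begin{lemma}\label{lm:change}
For $v\in V(\bA)$ the natural map $Y_\delta(V',vp)\to\pi^{-1}(\bar v)$ is surjective, and its fibres are torsors under $H^0(\cV)$.
\end{lemma}
\begin{proof}
The $V'(\bA)$-orbits in $V(\bA)p$ are indexed by $\bar V(\bA)/\cV(\bO)$. The group $\bar V(K)=V(K)/V'(K)$ permutes transitively those that lie over a given class in $H^1(\cV)$, with stabilizer $H^0(\cV)$. It remains to note that $V(K)$ acts freely on the entry $\gamma$.
\end{proof}

Let $\tilde\alpha$ be the highest root.

\begin{proposition}\label{pr:root}
For $a,b\in G(\bA_k)$ and $x\in U_{\tilde\alpha}(\bA_k)$ one has $[\Mod_\delta(xa,b)]\approx[\Mod_\delta(a,b)]$.
\end{proposition}
\begin{proof}
Put $p=aG(\bO)$. If $\la\tilde\alpha,\omega_i\ra=1$ for some $i$, then $U_2=1$ and $U_{\tilde\alpha}\subset U$. The assertion is then Theorem~\ref{th:lin} with $S$ a point.

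Otherwise $G$ has type $G_2$, $F_4$ or $E_8$. In these cases $\tilde\alpha^\vee=\omega_i$ for some $i$, the root $\alpha_i$ is long, and $U_2=U_{\tilde\alpha}$. Put $\beta=\tilde\alpha-\alpha_i$ and $V=U_\beta U_{\tilde\alpha}\subset U$. This is a standard subgroup. It is a two-dimensional vector group on which $B$ acts linearly, and the $\mathrm{SL}_2$ attached to $\alpha_i$ acts on it by the standard representation.

By the Iwasawa decomposition we may take $a\in B(\bA_k)$. Then $aV(\bO)a^{-1}$ is the lattice of a rank two bundle $\cW$ on $C$. Put $H=H^1(\cW)$, $h=\dim H$ and $Y=Y_\delta(V,p)$. Let $Y_v$ be the fibre of $\pi:Y\to H$ over $v$. Lemma~\ref{lm:change} with $V'=1$ gives
\[
[\Mod_\delta(xa,b)]=\LL^{h^0(\cW)}[Y_{\bar x}]\qquad\text{for }x\in V(\bA_k).
\]
So it is enough to prove that $[Y_{v_0}]\approx[Y_0]$ for every $k$-point $v_0$ of $H$. We may assume $h\ge1$.

We use a Radon transform. For a constructible subset $\Psi\subset H^\vee$ put
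\[
I(\Psi,v_0)=\bigl[\{(\psi,\eta)\in\Psi\times Y:\ \psi(\pi(\eta))=\psi(v_0)\}\bigr].
\]
Projection to $Y$ gives
\[
I(H^\vee,v_0)=\LL^{h-1}[Y]+(\LL^h-\LL^{h-1})[Y_{v_0}].
\]
The element $\LL^h-\LL^{h-1}$ is invertible in $\hM$, and $I(\{0\},v_0)=[Y]$. It therefore suffices to prove $I(\Psi,v_0)\approx I(\Psi,0)$ for the members $\Psi$ of some finite partition of $H^\vee-\{0\}$ that does not depend on $\delta$.

By Serre duality, a non-zero $\psi\in H^\vee$ is a non-zero map $\cW\to\Omega_C$. Let $\ell_\psi\subset V_K$ be its generic kernel and $\cQ_\psi$ its image. Let $H_\psi$ be the kernel of $H\to H^1(\cQ_\psi)$. The linear form $\psi$ vanishes on $H_\psi$. Choose $\Psi$ so that $h_0=h^0(\cQ_\psi)$ and $h_1=\dim H_\psi$ are constant on it. Fix a linear section $v\mapsto\tilde v$ of $V(\bA)\to H$ defined over $k$, and put
\[
S=\{(\psi,v)\in\Psi\times H:\ \psi(v)=\psi(v_0)\}.
\]
Apply Lemma~\ref{lm:change} with $V'=\ell_\psi$. It shows that $Y_\delta(\ell_\psi,\tilde vp)$ is an $H^0(\cQ_\psi)$-torsor over $\pi^{-1}(v+H_\psi)\subset Y$. Since $H_\psi\subset\ker\psi$, we obtain
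\begin{equation}\label{eq:radon}
\Bigl[\coprod_{(\psi,v)\in S}Y_\delta(\ell_\psi,\tilde vp)\Bigr]=\LL^{h_0+h_1}\,I(\Psi,v_0).
\end{equation}

There is an element $s_\psi\in G(K)$, depending constructibly on $\psi$, which normalizes $V$ and conjugates $\ell_\psi$ to $U_{\tilde\alpha}$. Namely, take the unique such element of $U_{-\alpha_i}(K)$ if $\ell_\psi\ne U_\beta$, and a fixed representative of the reflection in $\alpha_i$ otherwise. Left multiplication by $s_\psi$ identifies $Y_\delta(\ell_\psi,p')$ with $Y_\delta(U_2,s_\psi p')$ for every $p'$. Moreover $s_\psi\tilde vp\in U(\bA)s_\psi p$. By Theorem~\ref{th:lin}, the left side of \eqref{eq:radon} is
\[
\approx\Bigl[\coprod_{(\psi,v)\in S}Y_\delta(\ell_\psi,p)\Bigr]=\LL^{h-1}\Bigl[\coprod_{\psi\in\Psi}Y_\delta(\ell_\psi,p)\Bigr].
\]
The last expression does not involve $v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mix}]
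Consider the set of $x\in G(\bA_k)$ such that $[\Mod_\delta(xa,b)]\approx[\Mod_\delta(a,b)]$ for all $a$ and $b$. It is a subgroup. It contains $G(k(C))$, since for such $x$ one has $\Mod_\delta(xa,b)=x\Mod_\delta(a,b)$. It contains $U_{\tilde\alpha}(\bA_k)$ by Proposition~\ref{pr:root}. All long root subgroups are conjugate under $G(k)$, so it contains $\bE$. The assertion for the second argument follows from \eqref{eq:iota}, because $\iota(\bE)=\bE$.
\end{proof}

\section{Proof of Theorem~\ref{th:lin}}\label{sect:proof}

Write $\omega=\omega_i$ and $\bar U=U/U_2$, and let $P=MU$ be as in Section~\ref{sect:count}. The group $M$ acts linearly on the vector group $\bar U$, and $\omega(f)$ acts as multiplication by $f$.

Fix $s\in S$. By the Iwasawa decomposition, the orbit $U(\bA)p_1(s)$ contains a unique point of the form $mG(\bO)$ with $m\in M(\bA)$. We may take $m\in B(\bA)$ as well. This point is the limit of $\omega(c)p_1(s)$ as $c\to0$, so it stays in a bounded subset of $\Gr$ as $s$ varies. Let $\cV$ be the vector bundle with lattice $\Ad(m)\bar U(\bO)$. Put $Y=Y_\delta(U,mG(\bO))$, and let $\pi:Y\to H^1(\cV)$ be the map of Section~\ref{sect:red2}. Below, \emph{bounded} means bounded independently of $s$ and $\delta$.

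\subsection{An outline of the proof}\label{sect:outline}
By Lemma~\ref{lm:change} we have to compare two fibres of $\pi$. We shall divide $Y$ into classes with the following properties:

\smallskip
(i) each class is an affine space, and the restriction of $\pi$ to it is an affine map;

(ii) the union of the classes on which $\pi$ is not surjective has dimension at most $e(\delta)-d_i/3+c$, with $c$ bounded.

\smallskip\noindent
Each of the remaining classes then contributes equally to all fibres of $\pi$. One moves inside a class by multiplying $\gamma$ by $\omega(f)$, where $f\in K^\times$. This moves the divisor along which the modification meets $X_i$ in a linear system. The bundle changes at the same time, and the resulting change of $\pi$ is linear in $f$.

\subsection{Construction of the classes: proof of property (i)}
Let $(p,\gamma)$ represent a point of $Y$. Choose $a\in P(\bA)$ with $p=aG(\bO)$; it is unique up to $P(\bO)$. Put $h=a^{-1}\gamma b$. The types $\lambda_y$ and the set of good points of $h$ do not depend on the choice of $a$. Put
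\[
Z=\sum_{y\text{ bad}}y,\qquad D=\sum_{y\text{ good}}\la\alpha_i,\lambda_y\ra\,y.
\]
These are disjoint effective divisors, and $x_0\in Z$. We say that $a$ is \emph{adapted} if $h_y\in t^{\lambda_y}G(\cO_y)$ for every good $y$. Adapted elements exist by the definition of good points.

Let $f\in1+H^0(\cO_C(D-Z))$. Then $f$ has the value $1$ on $Z$, so $f\ne0$. For an adapted $a$, put
\[
a'=\omega(f)\,a\,\omega(f)^{-1},\qquad f*(p,\gamma)=(a'G(\bO),\ \omega(f)\gamma).
\]

\begin{lemma}\label{lm:move}
The pair $f*(p,\gamma)$ represents a point of $Y$. This point depends only on $f$ and on the point represented by $(p,\gamma)$. Its divisors are $Z$ and $D+\dv f$, and $a'$ is adapted to it.
\end{lemma}
\begin{proof}
Since $\omega$ is central in $M$, we have $a'\in U(\bA)a$. Further,
\[
a'^{-1}\omega(f)\gamma b=\omega(f)h.
\]
At a bad point $f$ is a unit, so the type does not change and the point stays bad. At a good point we have $\omega(f)h_y\in t^{\lambda'_y}G(\cO_y)$, where $\lambda'_y=\lambda_y+\ord_y(f)\,\omega$. This coweight is dominant, because $\ord_yf\ge-\la\alpha_i,\lambda_y\ra$. As $\deg\dv f=0$, the total type is still $\delta$. This proves the first and the last assertion.

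Any other adapted element is $aq$, where $q\in P(\bO)$ and $q_y\in t^{\lambda_y}P(\cO_y)t^{-\lambda_y}$ at the good points. We must check that $\omega(f)q\omega(f)^{-1}\in G(\bO)$. This is clear at the bad points. At a good point write $q_y=vm_1$, with $m_1\in M(\cO_y)$ and $v\in t^{\lambda_y}U(\cO_y)t^{-\lambda_y}$. The element $\omega(f)$ commutes with $m_1$. It conjugates $v$ into $t^{\lambda'_y}U(\cO_y)t^{-\lambda'_y}$, which lies in $U(\cO_y)$ because $\lambda'_y$ is dominant.

Finally, if $(p,\gamma)$ is multiplied by $x\in U(K)$, then $xa$ is adapted to the new pair. So $f*(p,\gamma)$ is multiplied by $\omega(f)x\omega(f)^{-1}\in U(K)$.
\end{proof}

We define the \emph{class} of $(p,\gamma)$ to be the set of all points $f*(p,\gamma)$ of $Y$. By the lemma, $f'*(f*(p,\gamma))=(f'f)*(p,\gamma)$. Multiplication by $f$ is an affine isomorphism
\[
1+H^0(\cO_C(D+\dv f-Z))\to1+H^0(\cO_C(D-Z)).
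\]
Also, $f$ is determined by the coset $U(K)\omega(f)\gamma$. It follows that the classes form a partition of $Y$, and that each of them has a canonical structure of affine space.

Write an adapted element as $a=um_a$, with $u\in U(\bA)$ and $m_a\in mM(\bO)$. Then $\pi(p,\gamma)$ is the class of $\bar u\in\bar U(\bA)$, and
\begin{equation}\label{eq:linear}
\pi(f*(p,\gamma))=[f\bar u]\in H^1(\cV).
\end{equation}
This proves property (i).

\subsection{Degenerate classes: proof of property (ii)}
Call a point of $Y$ \emph{degenerate} if $\pi$ is not surjective on its class. By Lemma~\ref{lm:slice}, every point of $Y$ has a representative $(p,\gamma)$ with
\[
p=a_0G(\bO),\qquad a_0=mw,\qquad w\in U(K_{x_0}).
\]
Here $w$ has poles of bounded order, and $p$ runs over a set of bounded dimension. We may therefore fix $w$. By \eqref{eq:toGr}, it suffices to bound the dimension of the set of points $a_0^{-1}\gamma b\,G(\bO)\in\Gr_\delta$ for which $(p,\gamma)$ is degenerate. We work in one stratum of $\Gr_\delta$, with invariants $\sigma$, $z$ and $\kappa$.

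Let $(p,\gamma)$ be degenerate. An adapted element has the form $a=a_0vm_1$, with $v\in U(\bO)$ and $m_1\in M(\bO)$. Then $\bar u=\Ad(m)(\bar w+\bar v)$. By \eqref{eq:linear} and Serre duality there is a non-zero $\psi\in H^0(\cV^\vee\otimes\Omega_C)$ such that
\[
\sum_y\mathrm{res}_y\bigl(f\,\psi(\bar u)\bigr)=0\qquad\text{for all }f\in H^0(\cO_C(D-Z)).
\]
By Serre duality again, the adelic differential $\psi(\bar u)$ has zero class in $H^1(\Omega_C(Z-D))$. So there is a rational differential $\eta$ with
\begin{equation}\label{eq:eta}
\ord_y(\psi(\bar u)-\eta)\ge\ord_y(D-Z)\qquad\text{for all }y.
\end{equation}
The adelic differential $\psi(\bar u)$ is regular away from $x_0$, and its pole at $x_0$ has order at most some bounded integer $\nu\ge0$. Hence $\eta\in H^0(\Omega_C(Z+\nu x_0))$. This space has dimension at most $g+\nu+1+z$.

Now let $y$ be a good point of type $\omega$. The component at $y$ of our point of $\Gr_\delta$ is $v_yt^\omega G(\cO_y)$. The map
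\[
U(\cO_y)t^\omega G(\cO_y)/G(\cO_y)\to\bar U(\bar k),\qquad v_yt^\omega G(\cO_y)\mapsto\bar v_y\bmod t_y,
\]
is well defined, surjective and $U(\cO_y)$-equivariant. At $y$, condition \eqref{eq:eta} reads
\[
\psi(\Ad(m_y)\bar v_y)\equiv\eta\pmod{t_y}.
\]
For fixed $\psi$ and $\eta$, this is a condition of codimension one on the component at $y$, unless $\psi$ vanishes at $y$.

The bundles $\cV$ form a bounded family. So $h^0(\cV^\vee\otimes\Omega_C)$ is bounded, and so is the number of zeros of a non-zero $\psi$. We now repeat the count of Lemma~\ref{lm:count}. Choose first the positions of the points, then $\psi$ and $\eta$, and then the local components. This shows that the degenerate part of the stratum has dimension at most
\[
(e(\delta)-\kappa)+z-\sigma+c\le e(\delta)-\sigma+c,
\]
with $c$ bounded. Its dimension is also at most $e(\delta)-\kappa$. Since $\max(\sigma,\kappa)\ge d_i/3$, property (ii) follows.

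\subsection{End of the proof of Theorem~\ref{th:lin}}
Now let $s$ vary, and let $\mathcal Y$ be the disjoint union of the sets $Y$ over $s\in S$. After subdividing $S$ we may assume that $h_0=h^0(\cV)$ is constant. For $j=1,2$ let $\mathcal Y_j\subset\mathcal Y$ be the image of $\coprod_sY_\delta(U_2,p_j(s))$. By Lemma~\ref{lm:change}, the part of $\mathcal Y_j$ over each $s$ is one fibre of $\pi$, and
\[
\Bigl[\,\coprod_{s\in S}Y_\delta(U_2,p_j(s))\Bigr]=\LL^{h_0}[\mathcal Y_j].
\]

The classes and their affine structures involve no choices, so they are constructible on $\mathcal Y$. Let $\mathcal B$ be the constructible set of non-degenerate classes. By property (i), the non-degenerate part of $\mathcal Y_j$ maps onto $\mathcal B$. Its fibre over a class is an affine space of dimension
\[
h^0(\cO_C(D-Z))-h^1(\cV),
\]
which does not depend on $j$. By Lemma~\ref{lm:constr}, the non-degenerate parts of $\mathcal Y_1$ and $\mathcal Y_2$ have the same class in $\cM$. By property (ii), the degenerate parts have dimension at most $e(\delta)-d_i/3+c+\dim S$. Hence $[\mathcal Y_1]\approx[\mathcal Y_2]$. This proves Theorem~\ref{th:lin}, and with it Theorems~\ref{th:mix} and~\ref{th:main}. \qed

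\section{An application}\label{sect:app}

The next statement is a motivic counterpart of the equidistribution of Hecke correspondences.

\begin{theorem}\label{th:hecke}
Let $k$ be algebraically closed, and let $\cE$ and $\cE'$ be any principal $G$-bundles on $C$. Let $\Mod_\delta(\cE,\cE')$ be the variety of isomorphisms between their generic fibres that have type $\delta$. It is empty unless $\delta$ lies in one particular coset of $Q^\vee$. For $\delta$ in this coset,
\[
[\Mod_\delta(\cE,\cE')]\approx\tau\,\LL^{e(\delta)}.
\]
\end{theorem}
\begin{proof}
By the theorem of Steinberg and Borel--Springer, both bundles are generically trivial. So they are given by elements $a,b\in G(\bA)$. The type modulo $Q^\vee$ is a homomorphism $G(\bA)\to\Lambda/Q^\vee$ that is trivial on $\bE$. This gives the first assertion.

In the proof of Theorem~\ref{th:main} we saw that $\bE$ contains $\mu(\bA^\times)$ for $\mu\in Q^\vee$. If $\alpha$ is a short root, there is a long root $\beta$ with $\la\alpha,\beta^\vee\ra=1$. Conjugate $U_\alpha(K)$ by $\beta^\vee(\bA^\times)$, and note that every adele is a sum of two ideles. This shows that $\bE\supset U_\alpha(\bA)$. Thus $\bE\supset N(\bA)$.

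By the Iwasawa decomposition, $\bE\backslash G(\bA)/G(\bO)$ is therefore a quotient of $\Pic(C)\otimes(\Lambda/Q^\vee)$. This group is $\Lambda/Q^\vee$, because $J(k)$ is divisible. By Theorem~\ref{th:mix} we may then replace $a$ and $b$ by elements $t^{\mu_1}$ and $t^{\mu_2}$ as in Proposition~\ref{pr:unstable}, and that proposition gives the result.
\end{proof}

\appendix
\section{Constructible sets and Euler products}

A \emph{constructible set} is a constructible subset of a $k$-variety. A map is \emph{constructible} if its graph is. Constructible bijections preserve classes in $\cM$. The quotient of a constructible set by a constructible equivalence relation is again a constructible set, by elimination of imaginaries in algebraically closed fields \cite{Po}.

\begin{lemma}\label{lm:constr}
Let $Y\to Y'$ be a surjective constructible map.

{\rm(a)} If its fibres are affine spaces of dimension $n$, and taking affine combinations in the fibres is a constructible operation, then $[Y]=\LL^n[Y']$.

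{\rm(b)} If its fibres are the orbits of a free constructible action of a split connected solvable $k$-group $H$, then $[Y]=[H][Y']$.
\end{lemma}
\begin{proof}
Work over the perfect closure of the residue field of a generic point of $Y'$. By Hilbert's Theorem 90, the fibre has an affine frame in case (a) and a rational point in case (b). Spread this out and use noetherian induction.
\end{proof}

By means of the uniformizers $t_y$, the set $\Gr_\delta$ is a finite union of spaces of configurations on $C$ with labels in orbits of the affine Grassmannian. So it is constructible. A subset of $\Gr$ is \emph{bounded} if it lies in finitely many $\Gr_\delta$. Constructible maps to $\Gr$ have bounded image by definition. If $p$ lies in a bounded set and $\delta$, $b$ are fixed, the elements of $\Mod_\delta(p,b)$ are morphisms $C\to X$ of bounded degree.

For fixed $\delta$, the conditions and operations used in this paper involve only rational functions of bounded degree and jets of bounded order at a bounded number of points. They are therefore constructible by Chevalley's theorem. The next lemma shows that this applies to the sets $Y_\delta(V,p)$, also in families: they are quotients of bounded sets of pairs.

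\begin{lemma}\label{lm:slice}
Let $V$ be a standard subgroup, and let $p=aG(\bO)$, with $a\in B(\bA)$, run over a bounded set. Put $\rho^\vee=\sum\omega_i$. There is $\nu\ge0$, independent of $p$, such that every $V(K)$-orbit in $V(\bA)p$ contains a point $awG(\bO)$ with
\[
w\in t^{-\nu\rho^\vee}V(\cO_{x_0})\,t^{\nu\rho^\vee}.
\]
These points lie in a bounded set. For each $p$ they form a set of dimension at most $\nu\la2\rho,\rho^\vee\ra$.
\end{lemma}
\begin{proof}
Regard $t=t_{x_0}$ as an idele and put $V_\nu=at^{-\nu\rho^\vee}V(\bO)t^{\nu\rho^\vee}a^{-1}$. Filter $V$ by normal subgroups of $B$ whose successive quotients are root groups. The graded pieces of $V_\nu$ are the lattices of line bundles $\mathcal L_\alpha(\nu\la\alpha,\rho^\vee\ra x_0)$, where $\deg\mathcal L_\alpha$ is bounded. For large $\nu$ all these bundles have vanishing $H^1$, so $V(\bA)=V(K)V_\nu$. The points in the statement are exactly those of $V_\nu p$.
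\end{proof}

The last lemma is a version, relative to the spaces of divisors, of standard properties of power structures and motivic Euler products \cite{GLM,Bi}. For $n\in\N^{2r}$ let $\cC_n$ be the Grothendieck group of constructible sets over $\cD_n$, with $\LL$ inverted. We filter it by absolute dimension, as we did $\cM$. Addition of divisors makes $\cC=\prod_n\cC_n\mathbf s^n$ a ring. A bar denotes the forgetful map $\cC_n\to\cM$.

\begin{lemma}\label{lm:euler}
Let $A_n$, $n\in\N^{2r}$, be constructible sets with $A_0$ a point, and define $\Conf_n$ as in Section~\ref{sect:red1}. Let $w$ be an integral linear form and $a_n=[A_n]\LL^{-w(n)}$. Assume that the $a_n$ satisfy the estimates of Lemma~\ref{lm:local}, and that
\[
(1-\LL^{-1})^{2r}\sum a_n=\prod_{j\ge2}(1-\LL^{-j})^{-l_j}.
\]
Then there are $R_n\in F_{-\epsilon|n|/2}\,\cC_n$ such that
\[
[\Conf_n]\LL^{-w(n)}=\sum_{n'+n''=n}\LL^{-|n'|}[\cD_{n'}]\cdot R_{n''},\qquad\sum_n\bar R_n=\prod_{j\ge2}\zeta_C(\LL^{-j})^{l_j}.
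\]
\end{lemma}
\begin{proof}
For a constructible set $Y$ and $n\ne0$ put
\[
\phi_n(Y)=\sum_j[\Sym^jY]\,\mathbf s^{jn},\qquad\Phi_n(Y)=\sum_j[\Sym^j(C\times Y)]\,\mathbf s^{jn}\in\cC.
\]
Both operations take disjoint unions to products. The fibres of $\Sym^j(Y\times\A^1)\to\Sym^jY$ are affine spaces of dimension $j$. So replacing $Y$ by $Y\times\A^1$ multiplies the $j$-th coefficients by $\LL^j$. Hence $\phi_n$ and $\Phi_n$ extend to homomorphisms on the additive group of $\cM$. If $x\in F_m$, then the $j$-th coefficients of $\phi_n(x)$ and $\Phi_n(x)$ lie in $F_{jm}$ and $F_{j(m+1)}$ respectively.

Consider series with constant term $1$ whose coefficients are constructible sets up to constructible bijection. The operation $\sum A_n\mathbf s^n\mapsto\sum[\Conf_n]\mathbf s^n$ is multiplicative on such series, since a function to a product is a pair of functions. It takes $\phi_n(Y)$ to $\Phi_n(Y)$. By induction on $|n|$ we can choose sets $B_n$, $B'_n$ with
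\[
\Bigl(\sum A_n\mathbf s^n\Bigr)\prod\phi_n(B'_n)=\prod\phi_n(B_n)
\]
as series of sets: at step $n$, add to each side the current $n$-th coefficient of the other side. Put $b_n=([B_n]-[B'_n])\LL^{-w(n)}$. Then
\[
\sum a_n\mathbf s^n=\prod\phi_n(b_n),\qquad\sum[\Conf_n]\LL^{-w(n)}\mathbf s^n=\prod\Phi_n(b_n).
\]

If $|n|=1$, then $b_n=a_n$, and we put $b'_n=b_n-\LL^{-1}$. For other $n$ we put $b'_n=b_n$. The first identity shows, by induction on $|n|$, that $b'_n\in F_{-\max(2,\epsilon|n|)}$ for all $n\ne0$. Define $R_n$ by $\sum R_n\mathbf s^n=\prod\Phi_n(b'_n)$. Since $1-\max(2,\epsilon|n|)\le-\epsilon|n|/2$, the $R_n$ satisfy the required bound. The required decomposition holds because
\[
\prod_{|n|=1}\Phi_n(\LL^{-1})=\sum\LL^{-|n|}[\cD_n]\,\mathbf s^n.
\]

For $x\in F_{-1}$ let $\Exp(x)\in\hM$ be the sum of the coefficients of $\phi_n(x)$; it does not depend on $n$. If $x\in F_{-m}$ with $m\ge1$, then $\Exp(x)\equiv1+x$ modulo $F_{-2m}$. So $\Exp$ extends to an injective continuous homomorphism $F_{-1}\hM\to1+F_{-1}\hM$. We have
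\[
\Exp\Bigl(\sum b'_n\Bigr)=(1-\LL^{-1})^{2r}\sum a_n=\Exp\Bigl(\sum l_j\LL^{-j}\Bigr).
\]
Therefore $\sum b'_n=\sum l_j\LL^{-j}$, and $\sum\bar R_n=\Exp([C]\sum b'_n)=\prod\zeta_C(\LL^{-j})^{l_j}$.
\end{proof}

\begin{thebibliography}{BHMM}

\bibitem[Ay]{Ay} B.~Aytekin, \emph{Higher-genus motivic height zeta functions for weighted projective stacks}, arXiv:2612.00856.

\bibitem[Bi]{Bi} M.~Bilu, \emph{Motivic Euler products and motivic height zeta functions}, arXiv:1802.06836.

\bibitem[BB]{BB} M.~Bilu, T.~Browning, \emph{A motivic circle method}, arXiv:2304.09645.

\bibitem[BDH]{BDH} M.~Bilu, R.~Das, S.~Howe, \emph{Zeta statistics and Hadamard functions}, arXiv:2012.14841.

\bibitem[Bo]{Bo} D.~Bourqui, \emph{Produit eul\'erien motivique et courbes rationnelles sur les vari\'et\'es toriques}, Compos. Math. 145 (2009).

\bibitem[BHMM]{BHMM} C.~P.~Boyer, J.~C.~Hurtubise, B.~M.~Mann, R.~J.~Milgram, \emph{The topology of the space of rational maps into generalized flag manifolds}, Acta Math. 173 (1994), 61--101.

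\bibitem[BK]{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[Bu]{Bu} A.~Burel, \emph{Equidistribution of curves in hypersurfaces of low degree}, arXiv:2611.17120.

\bibitem[CL]{CL} A.~Chambert-Loir, F.~Loeser, \emph{Motivic height zeta functions}, arXiv:1302.2077.

\bibitem[DP]{DP} C.~De Concini, C.~Procesi, \emph{Complete symmetric varieties}, in: Invariant theory, Lecture Notes in Math. 996, Springer, 1983.

\bibitem[DS]{DS} C.~De Concini, T.~A.~Springer, \emph{Compactification of symmetric varieties}, Transform. Groups 4 (1999).

\bibitem[DL]{DL} J.~Denef, F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem[Fa1]{Fa1} L.~Faisant, \emph{Geometric Batyrev--Manin--Peyre for equivariant compactifications of additive groups}, arXiv:2106.11898.

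\bibitem[Fa2]{Fa2} L.~Faisant, \emph{Motivic distribution of rational curves and twisted products of toric varieties}, arXiv:2302.07339.

\bibitem[Fa3]{Fa3} L.~Faisant, \emph{Motivic counting of rational curves with tangency conditions via universal torsors}, arXiv:2502.11704.

\bibitem[GMO]{GMO} A.~Gorodnik, F.~Maucourant, H.~Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Gr]{Gr} J.~Gravesen, \emph{On the topology of spaces of holomorphic maps}, Acta Math. 162 (1989), 247--286.

\bibitem[GLM]{GLM} S.~M.~Gusein-Zade, I.~Luengo, A.~Melle-Hern\'andez, \emph{A power structure over the Grothendieck ring of varieties}, Math. Res. Lett. 11 (2004).

\bibitem[Pe]{Pe} E.~Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer, 2021.

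\bibitem[Po]{Po} B.~Poizat, \emph{Une th\'eorie de Galois imaginaire}, J. Symbolic Logic 48 (1983).

\bibitem[STT]{STT} J.~Shalika, R.~Takloo-Bighash, Yu.~Tschinkel, \emph{Rational points on compactifications of semi-simple groups}, J. Amer. Math. Soc. 20 (2007).

\bibitem[TTT]{TTT} R.~Takloo-Bighash, S.~Tanimoto, Yu.~Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\end{thebibliography}

\end{document}
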